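\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\calA}{\mathcal A}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calG}{\mathcal G}
\newcommand{\calI}{\mathcal I}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calX}{\mathcal X}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}

\title{The optimal regularity of Manhattan curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

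\begin{abstract}
We determine the regularity of the Manhattan curve of an arbitrary pair of hyperbolic metrics on a non-elementary hyperbolic group. The curve is always $C^2$, and its second derivative is positive unless the metrics are roughly similar. This is optimal: on every such group there are pairs for which the second derivative violates any prescribed modulus of continuity on every interval. In particular, Manhattan curves need not be analytic. The positive result also holds for metrics compatible with a cubulation that has a contracting element. In both settings we find the exact order of growth of the number of elements whose two lengths are in a given ratio up to a bounded error.

These results come from a theorem about subshifts of finite type: the pressure is $C^2$ on the space of all almost additive potentials, and their Gibbs measures satisfy the central limit theorem. The main tool is a new estimate for the speed of convergence of the conditional entropies of a quasi-Bernoulli measure.
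\end{abstract}

\maketitle

\section{Introduction}

A group can act geometrically in many inequivalent ways, and a basic problem is to describe the lengths of group elements in one action when their lengths in another are large. If both lengths are Birkhoff sums of H\"older functions over a subshift of finite type, then transfer operators give very precise answers. For general actions the lengths are additive only up to a bounded error, and no spectral gap is available. This paper determines how much of the theory survives.

Throughout, $\G$ is a non-virtually cyclic group acting properly and cocompactly on a graph $\calX$, and we assume one of the following:
\begin{itemize}
\item[(H)] $\G$ is hyperbolic and $\calX$ is its Cayley graph for a finite symmetric generating set $S$;
\item[(C)] $\calX$ is the 1-skeleton of a $\mathrm{CAT}(0)$ cube complex, and the action has a contracting element.
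\end{itemize}
We fix a base vertex $o$ and write $|g|_\calX=d_\calX(o,go)$.

\begin{definition}
A function $\psi:\G\to\R$ is \emph{coarsely additive} if, for every $R$, the quantity $\psi(gh)-\psi(g)-\psi(h)$ is bounded on the set of pairs with $|g|_\calX+|h|_\calX-|gh|_\calX\le R$. We let $\calD(\calX)$ be the set of left-invariant pseudometrics $d$ on $\G$ that are quasi-isometric to a word metric via the identity, and for which $|g|_d:=d(1,g)$ is coarsely additive.
\end{definition}

In case (H) this is the usual space $\calD_\G$ of hyperbolic left-invariant pseudometrics quasi-isometric to a word metric \cite{Furman,BHM,CR2}. It contains the orbit pseudometric of every geometric action of $\G$ on a geodesic space, for instance that of any Riemannian metric on a closed manifold with fundamental group $\G$. In case (C) it contains the orbit pseudometrics of all cubulations with the same coarse median structure as $\calX$ (see \cite{FLS}), with arbitrary invariant lengths on the hyperplanes. Two elements $d,d_\ast$ of $\calD(\calX)$ are \emph{roughly similar} if $d_\ast-\tau d$ is bounded for some $\tau>0$.

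\subsection{Manhattan curves}
For $d,d_\ast\in\calD(\calX)$ and $s\in\R$, let $\theta_{d_\ast/d}(s)$ be the abscissa of convergence of
\[
t\mapsto\sum_{g\in\G}e^{-s|g|_{d_\ast}-t|g|_d}.
\]
The function $\theta_{d_\ast/d}$ is the \emph{Manhattan curve} of the pair. For hyperbolic groups one obtains the same function from conjugacy classes and translation lengths \cite{CT1}.

These curves go back to Burger \cite{Burger}. They are known to be analytic in a number of cases, including pairs of cocompact Fuchsian representations (Sharp \cite{Sharp}), word metrics and strongly hyperbolic metrics on hyperbolic groups (Cantrell and Tanaka \cite{CT2}), and compatible pairs of virtually co-special cubulations (Cantrell and Reyes \cite{CR}). Each of these results relies on a coding by H\"older potentials. For arbitrary pairs in $\calD_\G$, Cantrell and Tanaka \cite{CT1} proved that the curve is $C^1$. Recently Cantrell, Carrasco, Corso and Rodr\'iguez Hertz \cite{CCCR} proved $C^1$ regularity for quasimorphisms on subshifts, and deduced it for metrics on right-angled Artin and Coxeter groups. As far as we know, no further regularity was known in general, and no non-analytic example was known in $\calD_\G$. Our first two theorems close this gap.

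\begin{theorem}\label{thm.C2}
For all $d,d_\ast\in\calD(\calX)$ the Manhattan curve $\theta_{d_\ast/d}$ is of class $C^2$. If $d$ and $d_\ast$ are not roughly similar, then $\theta''_{d_\ast/d}(s)>0$ for every $s\in\R$.
\end{theorem}

\begin{theorem}\label{thm.sharp}
Let $\G$ be a non-elementary hyperbolic group with a word metric $d_S$, and let $\omega:\R_{>0}\to\R_{>0}$ satisfy $\omega(t)\to0$ as $t\to0$. Then there exists $d_\ast\in\calD_\G$ such that $\theta=\theta_{d_\ast/d_S}$ satisfies
\[
\sup_{s\neq s'\in I}\frac{|\theta''(s)-\theta''(s')|}{\omega(|s-s'|)}=\infty
\]
for every non-empty open interval $I$. In particular, $\G$ has Manhattan curves that are not $C^{2,\alpha}$ on any interval, for any $\alpha>0$.
\end{theorem}

The proof shows that this behavior is generic in the sense of Baire.

\subsection{Correlation of lengths}
A finer problem is to count the elements for which $|g|_{d_\ast}-\eta|g|_d$ stays bounded. For two hyperbolic structures on a closed surface, Schwartz and Sharp \cite{SS} obtained an asymptotic of the form $Ce^{\lambda T}/T^{3/2}$ for closed geodesics; the corresponding order for group elements is $e^{\lambda T}/T^{1/2}$. For compatible cubulations and for word metrics, Cantrell and Reyes \cite{CR} found the exponential rate, with an error term that is allowed to shrink. We obtain the exact order of growth for every pair.

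\begin{theorem}\label{thm.corr}
Let $d,d_\ast\in\calD(\calX)$ be not roughly similar, and let $\theta=\theta_{d_\ast/d}$. For $s\in\R$ set $\eta=-\theta'(s)$ and $\calI=\theta(s)+s\eta$. Then $\calI>0$, and for every sufficiently large $R$ there is $C\geq1$ such that
\[
C^{-1}\frac{e^{\calI T}}{\sqrt T}\le\#\left\{g\in\G:|g|_d\le T,\ \bigl||g|_{d_\ast}-\eta|g|_d\bigr|\le R\right\}\le C\frac{e^{\calI T}}{\sqrt T}
\]
for all large $T$.
\end{theorem}

A statement valid on all of $\calD(\calX)$ has to survive bounded perturbations of the metrics. This accounts for the large window and the multiplicative constant.

\subsection{Almost additive potentials}
Consider a mixing subshift of finite type $(\Sigma,\sigma)$, and let $W$ be its set of non-empty finite words. As in \cite{CRH,CCCR}, a \emph{quasimorphism} is a function $\ph:W\to\R$ with finite \emph{defect}
\[
D(\ph)=\sup_{uv\in W}|\ph(uv)-\ph(u)-\ph(v)|.
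\]
Quasimorphisms form a Banach space $\calQ$ with norm $\|\ph\|=D(\ph)+\max_{|w|=1}|\ph(w)|$. The \emph{pressure} of $\ph$ is $P(\ph)=\lim_n\frac1n\log\sum_{|w|=n}e^{\ph(w)}$. There is a unique invariant probability measure $\mu_\ph$, the \emph{Gibbs measure}, which gives the cylinder of each word $w$ a mass comparable to $e^{\ph(w)-|w|P(\ph)}$ \cite{Barreira,Mummert}. For $\chi\in\calQ$ we put
\[
\chi_n(x)=\chi(x_0\cdots x_{n-1})\quad\text{and}\quad m_\ph(\chi)=\lim_{n\to\infty}\frac1n\int\chi_n\,d\mu_\ph .
\]

\begin{theorem}\label{thm.pressure}
The pressure $P:\calQ\to\R$ is twice continuously Fr\'echet differentiable, with
\[
DP(\ph)\chi=m_\ph(\chi)\quad\text{and}\quad D^2P(\ph)(\chi,\chi)=V_\ph(\chi):=\lim_{n\to\infty}\frac1n\operatorname{Var}_{\mu_\ph}(\chi_n).
\]
Under $\mu_\ph$, the variables $(\chi_n-nm_\ph(\chi))/\sqrt n$ converge in law to a centered Gaussian of variance $V_\ph(\chi)$. Moreover, $V_\ph(\chi)=0$ if and only if $\chi(w)-m_\ph(\chi)|w|$ is bounded on $W$.
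\end{theorem}

The Birkhoff sums of a continuous function with Bowen's property \cite{Bowen} define a quasimorphism. Thus, on a subshift of finite type, Bowen's hypothesis for uniqueness of the equilibrium state already implies the central limit theorem. Carrasco and Rodr\'iguez Hertz \cite{CRH} proved a central limit theorem for quasimorphisms with respect to Markov measures. The difficulty in Theorem \ref{thm.pressure} is that the measure is as irregular as the observable.

The main tool is the following estimate. Let $h_n$ be the conditional entropy of one symbol given the $n$ previous ones for the measure $\mu_\ph$, let $h=\lim h_n$, and set $e_n=\sqrt{n(h_n-h)}$. The Gibbs property gives $\sum_n(h_n-h)<\infty$, that is, $\sum_ke_{2^k}^2<\infty$. Doubling the length $n$ changes the normalized variance by a relative amount that we can bound in terms of the $e_r$ with $r\le n$, but only linearly, so square summability is not enough. In Proposition \ref{prop.key} we prove that
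\begin{equation}\label{eq.dini}
\sum_{k\geq0}e_{2^k}<\infty,
\end{equation}
with uniformity in $\ph$. The idea is that interactions at different scales can be made to add up at a single position of a typical sequence, while their total is bounded by the defect. We implement this by comparing the maxima of a stationary process over two intervals, in the spirit of the tightness argument of Dekking and Host \cite{DH} for branching random walks. The passage from \eqref{eq.dini} to the variance is modeled on the dyadic arguments of Ibragimov \cite{Ibragimov} and on the condition of Maxwell and Woodroofe \cite{MW}. The perturbations used for Theorem \ref{thm.sharp} are counting functions of the kind introduced by Epstein and Fujiwara \cite{EF}.

\subsection*{Organization}
Section \ref{sec.prelim} collects facts about Gibbs measures and reduces Theorem \ref{thm.pressure} to full shifts. We prove \eqref{eq.dini} in Section \ref{sec.entropy} and Theorem \ref{thm.pressure} in Section \ref{sec.pressure}. In Section \ref{sec.coding} we encode $\calD(\calX)$ by quasimorphisms, and in Section \ref{sec.main} we prove Theorems \ref{thm.C2}, \ref{thm.sharp} and \ref{thm.corr}.

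\section{Preliminaries}\label{sec.prelim}

\subsection{Gibbs measures on full shifts}
Let $\Sigma=\calA^\Z$ for a finite alphabet $\calA$. We write $x_I$ for the restriction of $x\in\Sigma$ to $I\subset\Z$, and we set $x^-=x_{<0}$ and $x^+=x_{\geq0}$. The measure of the cylinder of a word $w$ is denoted by $\mu(w)$.

Let $\ph\in\calQ$ have defect $D$. By almost additivity,
\begin{equation}\label{eq.partition}
\Bigl|\log\sum_{|w|=n}e^{\ph(w)}-nP(\ph)\Bigr|\le D.
\end{equation}
Weight the words of length $n$ by $e^\ph$, average over shifts and pass to a weak limit. This gives an invariant probability measure $\mu=\mu_\ph$ with
\begin{equation}\label{eq.gibbs}
\bigl|\log\mu(w)-\ph(w)+|w|P(\ph)\bigr|\le5D\quad\text{for all }w\in W.
\end{equation}
Hence the function
\[
\delta(u,v)=\log\frac{\mu(uv)}{\mu(u)\mu(v)}
\]
satisfies $|\delta|\le\Delta$ for any $\Delta\geq16D$. By martingale convergence it extends almost everywhere to left-infinite $u$ and right-infinite $v$. If $\mu^\pm$ is the law of $x^\pm$, then
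\begin{equation}\label{eq.qb}
d\mu=e^{\delta(x^-,x^+)}\,d\mu^-d\mu^+,\qquad|\delta|\le\Delta.
\end{equation}
It follows that $\liminf_n\mu(A\cap\sigma^{-n}B)\geq e^{-\Delta}\mu(A)\mu(B)$ for all Borel sets $A,B$, so every power of $\sigma$ is ergodic. Therefore $\mu_\ph$ is the only invariant probability measure for which the left side of \eqref{eq.gibbs} is bounded. In particular, $\ph\mapsto\mu_\ph(w)$ is continuous for each $w$.

\begin{convention}\label{conv}
In Sections \ref{sec.prelim}--\ref{sec.pressure} we fix $\ph_0\in\calQ$, consider only $\ph$ with $\|\ph-\ph_0\|\le1$, and use a common bound $\Delta$ for all of them. Expectations and $L^2$ norms refer to $\mu=\mu_\ph$. In Sections \ref{sec.prelim} and \ref{sec.entropy}, constants denoted by $C$ depend only on $\Delta$.
\end{convention}

The next lemma says that a modification at a random position of a long word cannot be detected.

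\begin{lemma}\label{lem.plant}
Let $x$ have a law that is absolutely continuous with respect to $\mu$. Fix $i_0$, and let $i$ be independent of $x$ and uniform in $\{i_0,\dots,n-i_0\}$. Then the total variation distance between the law of the word $x_{[-i,n-i)}$ and the measure $\mu$ on words of length $n$ tends to $0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
If $f$ is the density of $x$, then $\sigma^{-i}x$ has as density the average of the functions $f\circ\sigma^j$ for $i_0\le j\le n-i_0$. This average tends to $1$ in $L^1(\mu)$ by the ergodic theorem.
\end{proof}

\subsection{From subshifts to full shifts}

\begin{lemma}\label{lem.full}
Let $\calG$ be a finite strongly connected directed graph with at least one edge. There exist $\ell\geq1$, a finite alphabet $\calA$, a quasimorphism $\alpha$ on the full shift over $\calA$, and a map $p$ from words to paths in $\calG$ satisfying the following.
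\begin{enumerate}
\item The path $p(a_0\cdots a_n)$ is the concatenation $p(a_0a_1)\cdots p(a_{n-1}a_n)$ and has length $\ell n$.
\item Every path differs from one in the image of $p$ by boundedly many edges at its ends.
\item $\sum_{p(w)=\gamma}e^{\alpha(w)}=1$ for every $\gamma$ in the image of $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ be one cyclic class of vertices of $\calG$. Choose $\ell$ so that, for all $v,v'\in V$, the number $n(v,v')$ of paths of length $\ell$ from $v$ to $v'$ is positive. Let $N$ be a common multiple of these numbers, and put $\calA=V\times\{1,\dots,N\}$. For each pair $v,v'$ choose a map $j\mapsto\gamma(v,v',j)$ from $\{1,\dots,N\}$ onto these paths, with fibers of equal size. For $w=(v_0,j_0)\cdots(v_n,j_n)$, let $p(w)$ be the concatenation of the paths $\gamma(v_i,v_{i+1},j_i)$, and set $\alpha(w)=-\log N+\sum_{i<n}\log(n(v_i,v_{i+1})/N)$. The three properties are immediate.
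\end{proof}

Present a mixing subshift of finite type as the edge shift of a graph $\calG$. The map $\ph\mapsto\hat\ph=\alpha+\ph\circ p$ is continuous and affine, and $P(\hat\ph)=\ell P(\ph)$. The image of $\mu_{\hat\ph}$ under $p$ is $\sigma^\ell$-invariant and ergodic, and it is comparable to $\mu_\ph$ on cylinders, so it equals $\mu_\ph$. Consequently it suffices to prove Theorem \ref{thm.pressure} for full shifts, and from now on all shifts are full.

\subsection{Conditional entropies}
Recall that $h_r=H_\mu(x_0\mid x_{[-r,0)})$ decreases to $h$, and that $e_r^2=r(h_r-h)$. Define
\[
J_n^r(x)=\log\mu(x_{[0,n)}\mid x_{<0})-\log\mu(x_{[0,n)}\mid x_{[-r,0)}),\qquad I(r,n)=\sum_{i=r}^{r+n-1}(h_i-h).
\]
Then $|J^r_n|\le2\Delta$, and the chain rule gives $\E J^r_n=I(r,n)\le(n/r)e_r^2$. For $c\in\Z$ set $\delta_c(x)=\delta(x_{<c},x_{\geq c})$. Passing to the limit in the corresponding identity for finite words, we have for $c\geq0$
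\begin{equation}\label{eq.cocycle}
\delta_0-\delta_c=\log\mu(x_{[0,c)}\mid x_{<0})-\log\mu(x_{[0,c)}\mid x_{\geq c}).
\end{equation}

\begin{lemma}\label{lem.local}
For all $n,r\geq1$ the following hold.
\begin{enumerate}
\item $C^{-1}I(r,n)\le\|J^r_n\|_2^2\le\bigl\|\max_{c\le n}|J^r_c|\bigr\|_2^2\le CI(r,n)$.
\item There are functions $f_0,\dots,f_n$ of $x_{[-r,n+r)}$ with
$\bigl\|\max_{0\le c\le n}|\delta_c-\delta_0-f_c|\bigr\|_2^2\le Cn(h_r-h)$.
\item For every word $b$, both $\delta(x^-,b)-\delta(x_{[-r,0)},b)$ and $\delta(b,x^+)-\delta(b,x_{[0,r)})$ have squared $L^2$ norm at most $C|b|\mu(b)^{-1}(h_r-h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sequence $c\mapsto e^{-J^r_c}$ is a martingale of mean $1$ for the filtration generated by $x_{<c}$. On $[-2\Delta,2\Delta]$ the functions $t^2$, $(e^{-t}-1)^2$ and $e^{-t}-1+t$ are comparable. So (1) follows from $\E J^r_n=I(r,n)$ and Doob's inequality. Reversing time changes neither $\Delta$ nor the numbers $h_r$, so the mirror image of (1) also holds.

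For (2), write the last logarithm in \eqref{eq.cocycle} as $\log\mu(x_{[0,n)}\mid x_{\geq n})-\log\mu(x_{[c,n)}\mid x_{\geq n})$. Then replace $x_{<0}$ by $x_{[-r,0)}$ and $x_{\geq n}$ by $x_{[n,n+r)}$, and bound the errors by (1) and its mirror image.

The first function in (3) equals $J^r_{|b|}$ on the event $x_{[0,|b|)}=b$. This event has probability at least $e^{-\Delta}\mu(b)$ given $x^-$, so the bound follows from (1). The second function is treated symmetrically.
\end{proof}

\section{Convergence of conditional entropies}\label{sec.entropy}

This section is devoted to the following uniform version of \eqref{eq.dini}.

\begin{proposition}\label{prop.key}
For every $\ph_0\in\calQ$ and $\ep>0$ there exist a neighborhood $U$ of $\ph_0$ and an integer $k_1$ such that $\sum_{k\geq k_1}e_{2^k}(\mu_\ph)\le\ep$ for all $\ph\in U$.
\end{proposition}

\subsection{Cross ratios}
The uniformity will come from the semicontinuity of the following quantity. For $\chi\in\calQ$ let
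\[
\kappa(\chi)=\sup_{u,u',v,v'\in W}\bigl(\chi(uv)+\chi(u'v')-\chi(uv')-\chi(u'v)\bigr).
\]
This is a seminorm, it is at most $4\|\chi\|$, and it vanishes on the word length. We write $\kappa=\kappa_\ph=\kappa(\log\mu_\ph)$, which is Birkhoff's projective diameter \cite{Birkhoff} of the matrix $(\mu(uv))_{u,v}$. It is the supremum of the \emph{cross ratios}
\[
[u,u';v,v']=\delta(u,v)+\delta(u',v')-\delta(u,v')-\delta(u',v).
\]
A \emph{random left extension} of a word $a$ is a word of some fixed length at least $|a|$, chosen according to $\mu$ conditioned on ending with $a$. Random right extensions are defined similarly.

\begin{lemma}\label{lem.ext}
Suppose that $[a,a';b,b']\geq\kappa-\ep$. Let $u,u'$ be random left extensions of $a,a'$, and let $v,v'$ be random right extensions of $b,b'$, all independent. Then $\E[u,u';v,v']\geq\kappa-C\ep$.
\end{lemma}

\begin{proof}
We have $\E e^{\delta(u,v)}=e^{\delta(a,b)}$, and likewise for the other three pairs. By independence,
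\[
\E\Bigl[e^{\delta(u,v')+\delta(u',v)}\bigl(e^\kappa-e^{[u,u';v,v']}\bigr)\Bigr]=e^{\delta(a,b')+\delta(a',b)}\bigl(e^\kappa-e^{[a,a';b,b']}\bigr)\le C\ep.
\]
The integrand is at least $C^{-1}(\kappa-[u,u';v,v'])$.
\end{proof}

\begin{lemma}\label{lem.kappa}
We have $\kappa_\ph\le\kappa_{\ph_0}+4\|\ph-\ph_0\|$.
\end{lemma}

\begin{proof}
We claim that $\kappa(\log\mu)\le\kappa(\log\mu+\beta)$ for every bounded function $\beta$ on $W$. Apply Lemma \ref{lem.ext} with $|u|=|u'|=i$ and $|v|=|v'|=n-i$, where $i$ is uniform in $\{i_0,\dots,n-i_0\}$ and $i_0$ exceeds the lengths of $a,a',b,b'$. By \eqref{eq.qb} and Lemma \ref{lem.plant}, each of the words $uv,u'v',uv',u'v$ has a law at total variation distance $o(1)$ from $\mu$ as $n\to\infty$. So the expectation of $\beta(uv)+\beta(u'v')-\beta(uv')-\beta(u'v)$ tends to $0$, and $\kappa(\log\mu+\beta)\geq\kappa-C\ep$. As $\ep$ is arbitrary, the claim follows.

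By \eqref{eq.gibbs}, the function $\log\mu_{\ph_0}+\ph-\ph_0$ differs from $\log\mu_\ph$ by a bounded function and a multiple of the word length. The claim then gives $\kappa_\ph\le\kappa_{\ph_0}+\kappa(\ph-\ph_0)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop.key}}
Choose words $a,a',b,b'$ whose cross ratio for $\mu_{\ph_0}$ exceeds $\kappa_{\ph_0}-\ep$. By Lemma \ref{lem.kappa} and continuity of $\ph\mapsto\mu_\ph$, there is a neighborhood $U$ of $\ph_0$ on which $[a,a';b,b']\geq\kappa_\ph-\ep$. Fix a power of two $M$ such that $M\geq|w|/\mu_\ph(w)$ for each of these four words $w$ and all $\ph\in U$. We stress that the constants $C$ below depend neither on $\ep$, nor on the four words, nor on $M$.

\medskip
\noindent\textbf{Step 1: a nearly saturated oscillation.}
For $c\in\Z$ put
\[
Z^+_c=[x_{<c},a';x_{\geq c},b'],\qquad Z^-_c=[x_{<c},a;x_{\geq c},b'].
\]
Both take values in $[-\kappa,\kappa]$. For an interval $I$ with endpoints in $M\Z$ define
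\[
Z^+(I)=\max_{c\in I\cap M\Z}Z^+_c,\qquad Z^-(I)=\min_{c\in I\cap M\Z}Z^-_c,\qquad O(I)=Z^+(I)-Z^-(I),
\]
and write $O_n=O([0,n])$. The oscillation $O(I)$ increases with $I$ and is at most $2\kappa$. We claim that, after shrinking $U$, there is $n_0=2^{k_0}\geq M$ such that
\begin{equation}\label{eq.saturate}
\mu(O_{n_0}\geq2\kappa-C\ep)\geq1/2\quad\text{for all }\ph\in U.
\end{equation}

Let $A_c$ be the event that $x_{<c}$ ends with $a$ and $x_{\geq c}$ begins with $b$. Use Lemma \ref{lem.ext} with $u'=a'$, $v'=b'$ and $|u|,|v|\to\infty$. Together with \eqref{eq.qb} it gives $\E[\kappa-Z^+_c\mid A_c]\le C_1\ep$, where $C_1$ depends only on $\Delta$. Now apply the ergodic theorem to $(\mu_{\ph_0},\sigma^M)$ to choose $n_0$, and then shrink $U$. We can arrange that, with probability at least $9/10$, the event $A_c$ occurs for a proportion greater than $\mu(ab)/2$ of the $c\in[0,n_0]\cap M\Z$. The proportion of $c$ for which $A_c$ occurs and $Z^+_c<\kappa-20C_1\ep$ has mean at most $\mu(ab)/20$. So it is less than $\mu(ab)/2$ with probability at least $9/10$. Hence $Z^+([0,n_0])\geq\kappa-20C_1\ep$ with probability at least $4/5$. Since $-Z_c^-=[a,x_{<c};x_{\geq c},b']$, the same argument with $a'$ in place of $a$ in the event $A_c$ applies to $-Z^-$. This proves \eqref{eq.saturate}.

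\medskip
\noindent\textbf{Step 2: locality.}
Let $m\geq M$ be a power of two and let $r\geq1$. There are functions $F^\pm$ of $x_{[-r,m+r)}$ such that
\begin{equation}\label{eq.local}
\bigl\|Z^\pm([0,m])-\delta_0-F^\pm\bigr\|_2\le C\sqrt{m/r}\;e_r.
\end{equation}
Indeed, $Z^+_c=\delta_c+\delta(a',b')-\delta(x_{<c},b')-\delta(a',x_{\geq c})$. We approximate $\delta_c-\delta_0$ using Lemma \ref{lem.local}(2). By Lemma \ref{lem.local}(3), for each $c$ the last two terms can be approximated with squared error at most $CM(h_r-h)$, and there are at most $2m/M$ values of $c$. The same holds for $Z^-$. Note that $\delta_0$ cancels in $O_m$.

\medskip
\noindent\textbf{Step 3: quantiles.}
Fix $N\geq4$ and a power of two $L\geq3N^2$. For a power of two $n\geq n_0$ let
\[
q_n=q_n(N)=\sup\{t:\mu(O_n\geq t)\geq1/N\}.
\]
Then $\mu(O_n\geq q_n)\geq1/N\geq\mu(O_n>q_n)$. By \eqref{eq.saturate},
\begin{equation}\label{eq.monotone}
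q_n\text{ is non-decreasing in }n,\quad\text{and}\quad2\kappa-C\ep\le q_n\le2\kappa.
\end{equation}
We claim that, for every power of two $m\geq n_0$,
\begin{equation}\label{eq.boost}
\mu\bigl(O_{L^2m}<q_m-CN^2L^{-1/2}e_{Lm}\bigr)\le C/N.
\end{equation}

By \eqref{eq.local} there is a function $F$ of $x_{[-Lm,2Lm)}$ with $\|O_m-F\|_2\le\beta:=CL^{-1/2}e_{Lm}$. Then $\mu(|O_m-F|>N^2\beta)\le N^{-4}$, and so $\mu(F\geq q_m-N^2\beta)\geq1/(2N)$. The functions $F\circ\sigma^{3Lmi}$, for $0\le i<N^2$, depend on disjoint consecutive windows. By \eqref{eq.qb}, the probability that all of them are less than $q_m-N^2\beta$ is at most $(1-e^{-\Delta}/(2N))^{N^2}\le C/N$. Outside an event of probability $N^{-2}$, each of them is within $N^2\beta$ of $O_m\circ\sigma^{3Lmi}$, which is at most $O_{L^2m}$. This gives \eqref{eq.boost}.

\medskip
\noindent\textbf{Step 4: comparing two intervals.}
Let $n=L^3m$ with $m\geq n_0$ a power of two, and consider $I_0=[0,n/L]$ and $I_1=n+I_0$. Both lie in $[0,2n]$. Since $Z^+(I_0)-Z^-(I_1)\le O_{2n}$, we have $Z^+(I_0)-Z^+(I_1)\le O_{2n}-O(I_1)$, and the same holds with the two intervals exchanged. So \eqref{eq.boost} shows that, outside an event of probability $C/N$,
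\[
|Z^+(I_0)-Z^+(I_1)|\le q_{2n}-q_m+CN^2L^{-1/2}e_{Lm}.
\]
Apply \eqref{eq.local} to both intervals with $r=n$. It shows that $Z^+(I_0)-Z^+(I_1)$ is the sum of $\delta_0-\delta_n$, a function of $x_{\geq-n}$, and an error of $L^2$ norm at most $CL^{-1/2}e_n$. By \eqref{eq.cocycle}, $\delta_0-\delta_n$ is the sum of $J:=J^n_n$ and a function of $x_{\geq-n}$. We conclude that there is a function $H$ of $x_{\geq-n}$ with
\[
\mu(|J-H|>\tau)\le C/N,\quad\text{where }\tau=q_{2n}-q_{n/L^3}+CN^2L^{-1/2}(e_{n/L^2}+e_n).
\]

To eliminate $H$, write $J=J(u,z)$ with $u=x_{<-n}$ and $z=x_{\geq-n}$. Take $u,u',z$ independent with their marginal laws, and put $Y_n=J(u,z)-J(u',z)$. This variable does not depend on $N$ or $L$, and \eqref{eq.qb} gives
\begin{equation}\label{eq.tail}
\Prob(|Y_n|>2\tau)\le C/N.
\end{equation}
For any $n$ and fixed $z$, the average of $e^{J(u',z)}$ over $u'$ for the measure $\mu(\,\cdot\mid x_{[-n,0)})$ equals $1$. Hence $|J(u,z)|\le C\,\E[|Y_n|\mid u,z]$. As $I(n,n)\geq e_{2n}^2/2$, Lemma \ref{lem.local}(1) yields
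\begin{equation}\label{eq.eY}
e_{2n}\le C\|Y_n\|_2.
\end{equation}

\medskip
\noindent\textbf{Step 5: summation.}
Suppose that $t_j\geq0$ and $\Prob(|Y|>t_j)\le C4^{-j}$ for all $j\geq1$. Then almost surely $|Y|\le t_1+\sum_jt_{j+1}\mathbf 1_{\{|Y|>t_j\}}$, and so $\|Y\|_2\le C\sum_j2^{-j}t_j$.

We apply this to $Y_n$ with $n=2^k$. Take $N=4^j$ and $L=2^{l_j}$, where $l_j=l_0+8j$ and $l_0\geq0$ will be chosen in a moment. Then $N^2L^{-1/2}=2^{-l_0/2}$. If $k-3l_j\geq k_0$ we use \eqref{eq.tail}, and otherwise we take $t_j=4\Delta$. Writing $E_k=e_{2^k}$ and $q_{j,k}=q_{2^k}(4^j)$, we obtain from \eqref{eq.eY} that
\[
E_{k+1}\le C\sum_{j:\,k-3l_j\geq k_0}2^{-j}\Bigl(q_{j,k+1}-q_{j,k-3l_j}+2^{-l_0/2}(E_{k-2l_j}+E_k)\Bigr)+C\sum_{j:\,k-3l_j<k_0}2^{-j}.
\]
Choose $l_0$, depending only on $\Delta$, so that $C2^{-l_0/2}\le1/4$. The inequality then has the form
\[
E_{k+1}\le y_k+y_k'+\sum_{i=0}^kw_iE_{k-i}\qquad(k\geq0),
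\]
with non-negative terms. Here $\sum_iw_i\le1/2$, and $y'_k$ is the last sum above, which decays exponentially in $k$. Neither $(w_i)$ nor $(y_k')$ depends on $\ph\in U$. The term $y_k$ collects the differences of quantiles, which telescope, so \eqref{eq.monotone} gives
\[
\sum_ky_k\le C\ep\sum_j2^{-j}(3l_j+1)\le C\ep.
\]
By induction $E_k\le z_k+z'_k$, where $z$ and $z'$ solve the recursion with equality for the forcing terms $y$ and $y'$ respectively, starting from $z_0=0$ and $z_0'=\sqrt{\log\#\calA}$. We have $\sum z_k\le2\sum y_k\le C\ep$, while $z'$ is summable and independent of $\ph$. For $k_1$ large we get $\sum_{k\geq k_1}E_k\le C\ep$ on $U$. Since $C$ does not depend on $\ep$, the proposition follows. \qed

\section{Regularity of the pressure}\label{sec.pressure}

In this section we prove Theorem \ref{thm.pressure}. Constants may now depend on $\ph_0$. We take $\|\chi\|\le1$ and put $\bar\chi_n=\chi_n-nm_\ph(\chi)$, so that $|\E\bar\chi_n|\le1$. We say that a quantity depending on $k,\ph,\chi$ tends to zero \emph{uniformly at $\ph_0$} if it tends to zero as $k\to\infty$ and $\ph\to\ph_0$ jointly, uniformly in $\chi$. By Proposition \ref{prop.key} this holds for $\sum_{i\geq k}e_{2^i}$, and therefore also for $I(2^k,\infty)\le\sum_{i\geq k}e_{2^i}^2$.

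\subsection{The variance}
Set $\rho=1-e^{-\Delta}$.

\begin{lemma}\label{lem.mix}
Let $n\geq r$, and let $f$ be a function of $x_{[0,n)}$ with mean zero. For every $j\geq1$,
\[
\|\E[f\mid x_{<-jr}]\|_2\le\rho^{j-1}\|\E[f\mid x_{<0}]\|_2+Cj\sqrt{I(r,n)}\,\|f\|_2.
\]
\end{lemma}

\begin{proof}
The measure $\mu-e^{-\Delta}\mu^-\otimes\mu^+$ is positive with marginals $\rho\mu^\pm$. So Cauchy--Schwarz gives $\|\E[f\mid x_{<0}]\|_2\le\rho\|f\|_2$. Also,
\[
\E[f\mid x_{<0}]-\E[f\mid x_{[-r,0)}]=\E[f(1-e^{-J^r_n})\mid x_{<0}].
\]
Since $\E[f^2\mid x_{<0}]\le e^\Delta\|f\|_2^2$, Lemma \ref{lem.local}(1) bounds the $L^2$ norm of this difference by $C\sqrt{I(r,n)}\|f\|_2$.

Put $f_0=f$ and $f_i=\E[f_{i-1}\mid x_{[-ir,-(i-1)r)}]$. By the first estimate, $\|f_j\|_2\le\rho^{j-1}\|\E[f\mid x_{<0}]\|_2$. By the second, $\|\E[f_{i-1}-f_i\mid x_{<-jr}]\|_2\le C\sqrt{I(r,n)}\|f\|_2$ for $1\le i\le j$. Summing gives the result.
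\end{proof}

Let $s_n$ be the standard deviation of $\chi_n$, and let $b_n=\|\E[\chi_n\mid x_{<0}]-\E\chi_n\|_2$. Define $S_k=2^{-k/2}s_{2^k}$ and $B_k=2^{-k/2}b_{2^k}$.

\begin{lemma}\label{lem.var}
The limit $V_\ph(\chi)=\lim_kS_k^2$ exists, and the convergence is uniform at $\ph_0$. The quadratic form $V_\ph$ is bounded and depends continuously on $\ph$ in norm. Moreover, for $\ph$ near $\ph_0$ and all $n\geq1$, $\lambda>0$,
\begin{equation}\label{eq.max}
\|\bar\chi_n\|_2\le C\sqrt n\quad\text{and}\quad\mu\Bigl(\max_{i\le n}|\bar\chi_i|\geq\lambda\sqrt n\Bigr)\le C/\lambda^2.
\end{equation}
\end{lemma}

\begin{proof}
We have $|\chi_{2n}-\chi_n-\chi_n\circ\sigma^n|\le1$, and the covariance of $\chi_n$ and $\chi_n\circ\sigma^n$ has modulus at most $s_nb_n$. Hence $|s_{2n}-\sqrt2s_n|\le\sqrt2b_n+2$. Fix a power of two $j$ with $\rho^{j-1}\le1/10$. For $n$ divisible by $j$, Lemma \ref{lem.mix} with $r=n/j$ gives $b_{2n}\le\frac{11}{10}b_n+Ce_{n/j}s_n+2$. So for $2^k\geq j$,
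\begin{equation}\label{eq.rec}
|S_{k+1}-S_k|\le B_k+2^{1-k/2},\qquad B_{k+1}\le\tfrac45B_k+\gamma_kS_k+2^{1-k/2},
\end{equation}
where $\gamma_k=Ce_{2^k/j}$. It follows that
\[
S_{k+1}+5B_{k+1}\le(1+5\gamma_k)(S_k+5B_k)+12\cdot2^{-k/2}.
\]
By Proposition \ref{prop.key}, $S_k$ and $B_k$ are therefore bounded, uniformly in $k$, in $\chi$, and in $\ph$ near $\ph_0$. The second inequality in \eqref{eq.rec} now shows that $B_k$, and then $\sum_{i\geq k}B_i$, tend to zero uniformly at $\ph_0$. The first inequality gives the convergence of $S_k$. For fixed $k$, the form $S_k^2$ involves only finitely many cylinders and is norm continuous in $\ph$. Hence $V_\ph$ is norm continuous at $\ph_0$, which was arbitrary.

The first bound in \eqref{eq.max} follows from the boundedness of $S_k$ by writing $n$ in base two. For the second we may assume that $\lambda$ is large. Condition on the first $i$ with $|\bar\chi_i|\geq\lambda\sqrt n$ and on $x_{[0,i)}$. By \eqref{eq.qb}, the conditional second moment of $\bar\chi_{n-i}\circ\sigma^i$ is at most $Cn$. So $|\bar\chi_n|\geq\lambda\sqrt n/2$ with conditional probability at least $1/2$, and Chebyshev's inequality concludes the proof.
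\end{proof}

\begin{lemma}\label{lem.positive}
$V_\ph(\chi)=0$ if and only if $\chi(w)-m_\ph(\chi)|w|$ is bounded.
\end{lemma}

\begin{proof}
One direction is clear. Suppose that $V_\ph(\chi)=0$, and put $T_k=S_k-10B_k$, which tends to $0$. If $k$ is so large that $\sum_{i\geq k}\gamma_i\le1/100$, then \eqref{eq.rec} gives $T_{i+1}\geq(1-10\gamma_i)T_i-22\cdot2^{-i/2}$ for all $i\geq k$. Iterating, we find that $T_k\le C2^{-k/2}$, that is, $s_n\le10b_n+C$ when $n$ is a power of two.

On the other hand, choose $j$ and then $r$ so that $\rho^{j-1}+Cj\sqrt{I(r,\infty)}\le1/20$. Deleting the first $jr$ letters changes $\chi_n$ by at most $jr+1$. So Lemma \ref{lem.mix} gives $b_n\le s_n/20+C$ for all $n$. We deduce that $\|\bar\chi_n\|_2\le K$ for some $K>0$ and all powers of two $n$.

Now let $w,w'$ be words of equal length. Take independent $\mu$-random words $u,v$ with $|uwv|=n$, where $n$ is a large power of two and $|u|$ is chosen uniformly. By Lemma \ref{lem.plant}, the laws of $uwv$ and $uw'v$ are both close to $\mu$. So with positive probability both $\chi(uwv)$ and $\chi(uw'v)$ are within $2K$ of $nm_\ph(\chi)$. Hence $|\chi(w)-\chi(w')|\le4K+4$. Averaging over $w'$ gives the result.
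\end{proof}

\subsection{The central limit theorem}
Consider $P_n(t)=\frac1n\log\sum_{|w|=n}e^{\ph(w)+t\chi(w)}$. Then $nP_n'(t)$ and $nP_n''(t)$ are the mean and variance of $\chi$ for a probability measure on words of length $n$ that is comparable to $\mu_{\ph+t\chi}$. By \eqref{eq.max}, for $\ph$ near $\ph_0$ and $t$ small, we have $P_n'(0)\to m_\ph(\chi)$ and $0\le P_n''(t)\le C$. Hence the function
\[
R_{\ph,\chi}(t)=P(\ph+t\chi)-P(\ph)-tm_\ph(\chi)
\]
satisfies $0\le R_{\ph,\chi}(t)\le Ct^2$. In the same range, \eqref{eq.partition} and \eqref{eq.gibbs} give
\begin{equation}\label{eq.laplace}
\bigl|\log\E e^{t\bar\chi_n}-nR_{\ph,\chi}(t)\bigr|\le C,\quad\text{and so}\quad\E e^{t\bar\chi_n}\le Ce^{Cnt^2}.
\end{equation}

\begin{lemma}\label{lem.clt}
Consider a sequence of triples $(\ph,\chi,n)$ with $\|\chi\|\le1$, along which $\ph\to\ph_0$, $n\to\infty$ and $V_{\ph_0}(\chi)\to V$. Then the law of $\bar\chi_n/\sqrt n$ under $\mu_\ph$ converges to the centered Gaussian of variance $V$, and so do its exponential moments.
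\end{lemma}

\begin{proof}
By \eqref{eq.laplace} it suffices to prove convergence in law, and we may pass to subsequences. Fix a large $K$, and let $m$ be the power of two with $K\le n/m<2K$. We may assume that $n/m$ converges and that $K'=\lfloor n/m\rfloor$ is constant. Put $Y_l=\bar\chi_m\circ\sigma^{lm}/\sqrt m$ for $0\le l<K'$. By \eqref{eq.max},
\[
\Bigl\|\bar\chi_n/\sqrt n-\sqrt{m/n}\sum_lY_l\Bigr\|_2\le CK^{-1/2}+o(1).
\]
We may also assume that the vector $(Y_l)$ converges in law. By \eqref{eq.laplace} and Lemma \ref{lem.var}, the coordinates of the limit have mean zero, variance $V$, and third absolute moments bounded independently of $K$.

These coordinates are independent. Indeed, for fixed $j$ and $r$, the variable $Y_l$ differs uniformly by $o(1)$ from a function of $x_{[lm+jr,(l+1)m)}$. By Lemma \ref{lem.mix}, for $t\in\R$ the covariance of $e^{itY_l}$ with any function of $x_{<lm}$ bounded by $1$ is at most $C\rho^{j-1}+Cj\sqrt{I(r,\infty)}+o(1)$. The upper limit of this bound along our sequence is arbitrarily small if $j$ and then $r$ are large.

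The central limit theorem for independent variables with bounded third moments gives the conclusion when $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.pressure}]
Lemma \ref{lem.clt} gives the central limit theorem and the convergence of the variance along all integers, and Lemma \ref{lem.positive} gives the last assertion. It remains to differentiate $P$.

Consider a sequence along which $\ph\to\ph_0$, $t\to0^+$, $\|\chi\|=1$ and $V_{\ph_0}(\chi)\to V$. Fix $\lambda>0$ and take $n=\lfloor\lambda^2/t^2\rfloor$. By Lemma \ref{lem.clt}, $\log\E e^{t\bar\chi_n}\to\lambda^2V/2$. So \eqref{eq.laplace} gives $\limsup|t^{-2}R_{\ph,\chi}(t)-V/2|\le C/\lambda^2$. Since $\lambda$ is arbitrary, we obtain
\begin{equation}\label{eq.taylor}
P(\ph+\chi)=P(\ph)+m_\ph(\chi)+\tfrac12V_{\ph_0}(\chi)+o(\|\chi\|^2)\quad\text{as }(\ph,\chi)\to(\ph_0,0).
\end{equation}
In particular $DP(\ph_0)=m_{\ph_0}$. Now take $\|\chi'\|=\|\chi\|$, and apply \eqref{eq.taylor} to the pairs $(\ph_0,\chi)$, $(\ph_0+\chi,\chi')$ and $(\ph_0,\chi+\chi')$. This yields
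\[
m_{\ph_0+\chi}(\chi')-m_{\ph_0}(\chi')=V_{\ph_0}(\chi,\chi')+o(\|\chi\|^2),
\]
where $V_{\ph_0}(\cdot,\cdot)$ is the associated bilinear form. Hence $DP$ is Fr\'echet differentiable at $\ph_0$ with derivative $V_{\ph_0}$. This derivative is continuous in $\ph_0$ by Lemma \ref{lem.var}.
\end{proof}

\section{Encoding metrics via finite-state automata}\label{sec.coding}

We return to the group $\G$. Note that a coarsely additive function changes by a bounded amount when its argument is multiplied, on either side, by an element of a fixed finite set. Codings close to the following one appear in \cite{CT2,CR,CCCR}.

\begin{proposition}\label{prop.coding}
There exist a full shift with set of words $W$, a map $\pi:W\to\G$, a quasimorphism $\alpha$, a finite set $B\subset\G$ and $C\geq1$ satisfying the following.
\begin{enumerate}
\item $\psi\circ\pi\in\calQ$ for every coarsely additive $\psi$, and $|\pi(w)|_\calX\geq|w|-C$ for all $w$.
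\item $\G=B\pi(W)B$, and $1\le\sum_{\pi(w)=g}e^{\alpha(w)}\le C$ for every $g\in\pi(W)$.
\item In case \textup{(H)} there is $\ell\geq1$ such that $\pi(a_0\cdots a_n)=\pi(a_0a_1)\cdots\pi(a_{n-1}a_n)$ and $|\pi(a_0\cdots a_n)|_S=\ell n$.
\end{enumerate}
\end{proposition}

\begin{proof}
We start from a finite directed graph with edges labeled by elements of $\G$. The \emph{value} of a path is the product of its labels. We need three properties, with uniform constants:
\begin{itemize}
\item each element of $\G$ is the value of boundedly many paths;
\item if $g_0,\dots,g_n$ are the values of the prefixes of a path, then $g_0o,\dots,g_no$ are at bounded distance from distinct vertices lying in this order on a geodesic;
\item for each $g\in\G$, some geodesic from $o$ to $go$ is followed in this way, from end to end, by a translate of such a sequence.
\end{itemize}
In case (H) we take Cannon's automaton \cite{Cannon} for the lexicographically first geodesic words, keeping only the states that are accessible from the initial one. In case (C) we use the normal cube paths of Niblo and Reeves \cite{NR}. These are sequences of cubes, each with an oriented diagonal, defined by an invariant condition on consecutive cubes. Any two vertices are joined by exactly one of them, and the endpoints of its diagonals lie in order on a geodesic. We take as states representatives of the $\G$-orbits of cubes with an oriented diagonal. For each state $Q$ and each cube allowed to follow it, we choose one expression $gQ'$ for that cube with $Q'$ a state, and draw an edge from $Q$ to $Q'$ labeled $g$. The three properties hold in both cases.

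Next we use Yang's extension lemma and the fellow travel property of admissible paths \cite[Sec.~2]{Yang}. They provide $R$ such that, for any $f_1,\dots,f_k\in\G$, there exist $g,y_1,\dots,y_k\in\G$ for which every geodesic from $o$ to $go$ passes within $R$ of $y_1o,y_1f_1o,\dots,y_ko,y_kf_ko$, in this order. Apply this to a list that runs many times through a finite set $F\subset\G$. A path changes strongly connected component a bounded number of times, so one complete run through $F$ takes place in a single component $\calG$. Thus $F\subset B\G_\calG B$, where $\G_\calG$ is the set of values of paths in $\calG$, and $B$ is finite and independent of $F$. There are finitely many components, so one of them satisfies $\G=B\G_\calG B$.

Apply Lemma \ref{lem.full} to this component, and let $\pi(w)$ be the value of $p(w)$. After enlarging $B$, all the assertions follow.
\end{proof}

\section{Proof of the main theorems}\label{sec.main}

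We keep the notation of Proposition \ref{prop.coding}. Given $d,d_\ast\in\calD(\calX)$, we consider the quasimorphisms $\chi(w)=|\pi(w)|_d$ and $\chi^\ast(w)=|\pi(w)|_{d_\ast}$.

\subsection{Regularity}

\begin{proof}[Proof of Theorem \ref{thm.C2}]
By Proposition \ref{prop.coding}(2), the series defining $\theta=\theta_{d_\ast/d}$ converges if and only if $\sum_we^{\alpha(w)-s\chi^\ast(w)-t\chi(w)}$ does. By Proposition \ref{prop.coding}(1), the means $m_\ph(\chi)$ have a positive lower bound that is independent of $\ph$. So $\theta(s)$ is the unique solution $t$ of
\[
P(\alpha-s\chi^\ast-t\chi)=0.
\]
By Theorem \ref{thm.pressure} and the implicit function theorem, $\theta$ is $C^2$. For $\ph=\alpha-s\chi^\ast-\theta(s)\chi$ we get
\begin{equation}\label{eq.derivatives}
\theta'(s)=-\frac{m_\ph(\chi^\ast)}{m_\ph(\chi)},\qquad\theta''(s)=\frac{V_\ph(\chi^\ast+\theta'(s)\chi)}{m_\ph(\chi)}.
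\end{equation}
The quasimorphism $\chi^\ast+\theta'(s)\chi$ has mean zero. If $\theta''(s)=0$, then it is bounded by Theorem \ref{thm.pressure}. Since $\G=B\pi(W)B$, the function $d_\ast+\theta'(s)d$ is then bounded as well.
\end{proof}

\subsection{Optimality}
Assume (H) and write $|g|=|g|_S$. Let $\calE$ be the Banach space of functions $\psi:\G\to\R$ with $\psi(g^{-1})=\psi(g)$ and finite norm
\[
\|\psi\|_\calE=\sup_{g\in\G,\,a\in S}|\psi(ga)-\psi(g)|+\sup_{|gg'|=|g|+|g'|}|\psi(gg')-\psi(g)-\psi(g')|.
\]
By hyperbolicity, these are exactly the symmetric coarsely additive functions. The map $\psi\mapsto\psi\circ\pi$ is bounded from $\calE$ to $\calQ$.

Let $\mathcal B\subset\calE$ be the open ball of radius $1/2$ about $|\cdot|$. Each $\psi\in\mathcal B$ satisfies $\psi(g)\geq(|g|-1)/2$. If $c$ is a center of a geodesic triangle with vertices $x,y,z$, then
\[
\psi(x^{-1}y)+\psi(y^{-1}z)-\psi(x^{-1}z)=2\psi(y^{-1}c)+O(1),
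\]
which is bounded below. So adding a large constant to $\psi(x^{-1}y)$ for $x\neq y$ produces a metric in $\calD_\G$. By Proposition \ref{prop.coding}, its Manhattan curve with respect to $d_S$ is
\[
\theta_\psi(s)=\ell^{-1}P(\alpha-s\,\psi\circ\pi).
\]

Let $n\geq2$, and let $F$ be a symmetric set of elements of length $n$. Add to the Cayley graph the edges given by $F$, each of length $n-1$. Define $\xi_F(g)$ to be $|g|$ minus the new distance from $1$ to $g$. A \emph{realizing path} for $g$ is obtained from a shortest path in the new graph by replacing each new edge with a geodesic of length $n$; we call these geodesics its \emph{$F$-segments}. This is the construction of \cite{EF}.

\begin{lemma}\label{lem.count}
We have $0\le\xi_F(g)\le|g|/n$, and $\xi_F(g)$ is at most the number of $F$-segments in a realizing path. Realizing paths are $(2,4)$-quasigeodesics, and $\|\xi_F\|_\calE$ is bounded independently of $F$ and $n$.
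\end{lemma}

\begin{proof}
The first two assertions are immediate. Consider a subpath of length $k$ of a realizing path, with endpoints at distance $k'$. Replacing it by a geodesic destroys at most $k/n+2$ of the $F$-segments. Hence $k-k'\le k/n+2$, and so $k\le2k'+4$. By the Morse lemma, realizing paths are within a uniform Hausdorff distance $R$ of geodesics. Cutting a realizing path near a point of a geodesic shows that $|\xi_F(gg')-\xi_F(g)-\xi_F(g')|\le2R+1$ whenever $|gg'|=|g|+|g'|$. Finally, $|\xi_F(ga)-\xi_F(g)|\le2$ for $a\in S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.sharp}]
Write $\nabla_tf(s)=f(s+t)-f(s)$. For a non-degenerate compact interval $I\not\ni0$ with rational endpoints and an integer $K\geq1$, let
\[
\mathcal F_{I,K}=\bigl\{\psi\in\mathcal B:|\nabla_t^3\theta_\psi(s)|\le Kt^2\omega(t)\text{ whenever }t>0\text{ and }[s,s+3t]\subset I\bigr\}.
\]
This set is closed in $\mathcal B$. Since $\nabla^3_t\theta_\psi(s)=t^2\nabla_t\theta''_\psi(s')$ for some $s'\in[s,s+2t]$, any $\psi\in\mathcal B$ outside all the sets $\mathcal F_{I,K}$ satisfies the conclusion. By Baire's theorem it is enough to show that each $\mathcal F_{I,K}$ has empty interior.

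The functions at bounded distance from a multiple of $|\cdot|$ form a proper subspace of $\calE$. Otherwise, for $g$ of infinite order, the word length for $S\cup\{g^{\pm k}\}$ would be at bounded distance from $c_k|\cdot|$ with $c_k\to0$. Its exponential growth rate would then tend to infinity, although it is at most $\log(\#S+2)$. So if $\mathcal F_{I,K}$ has an interior point $\psi$, we may take it outside this subspace. By Theorem \ref{thm.C2}, $\theta_\psi''\geq c>0$ on $I$.

By Lemma \ref{lem.count}, there is $0<\ep\le1$ such that $\psi\pm\ep\xi_F\in\mathcal F_{I,K}$ for every $F$. Let $s_0$ be the left endpoint of $I$, and put
\[
\ph_s=\alpha-s\,\psi\circ\pi,\qquad\bar\psi=\psi+\theta_\psi'(s_0)|\cdot|.
\]
Then $m_{\ph_s}(\bar\psi\circ\pi)=\ell(\theta'_\psi(s_0)-\theta_\psi'(s))$. This vanishes at $s_0$ and is at most $-c(s-s_0)$ on $I$. By \eqref{eq.max} there is $A$ such that, for all $r\geq2$, the set
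\[
F=\{g\in\G:|g|=\ell r,\ |\bar\psi(g)|\le A\sqrt r\}
\]
contains $\pi(x_0\cdots x_r)$ with $\mu_{\ph_{s_0}}$-probability at least $1/2$. Put $\xi=\xi_F\circ\pi$ and $\psi'=\psi-\ep\operatorname{sgn}(s_0)\xi_F$. For $s\in I$ define
\[
\ph'_s=\ph_s+\ep|s|\xi,\qquad\Psi(s)=P(\ph'_s)-P(\ph_s)=\ell\bigl(\theta_{\psi'}(s)-\theta_\psi(s)\bigr).
\]
We will show that $\Psi$ has a bump at $s_0$ of height about $1/r$ and width about $1/\sqrt r$. By convexity of the pressure,
\begin{equation}\label{eq.sandwich}
0\le\ep|s|\,m_{\ph_s}(\xi)\le\Psi(s)\le\ep|s|\,m_{\ph_s'}(\xi)\le\ep|s|/r.
\end{equation}
The number $\xi(x_0\cdots x_{kr})$ is at least the number of $j<k$ with $\pi(x_{jr}\cdots x_{(j+1)r})\in F$. Hence
\begin{equation}\label{eq.peak}
\Psi(s_0)\geq\ep|s_0|/(2r).
\end{equation}

Now let $t=\Lambda/\sqrt r$ and $s\in\{s_0+t,s_0+2t,s_0+3t\}$, where $\Lambda$ is large and $r$ is large in terms of $\Lambda$. The constants $C$ below depend on neither of them. Let $E$ be the event that $x_0\cdots x_{3r}$ has a subword $w$ with $|w|\geq r/2$ and $|\bar\psi(\pi(w))|\le2A\sqrt r$.

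A realizing path for $\pi(x_0\cdots x_{kr})$ stays close to the geodesic through the points $\pi(x_0\cdots x_i)$. So the endpoints of each of its $F$-segments are close to two such points. If the smaller of the two indices lies in $[jr,(j+1)r)$, then $\sigma^{jr}x\in E$. The $F$-segments are disjoint subpaths of length $\ell r$ of a uniform quasigeodesic, so each $j$ arises at most $C$ times. Therefore $m_{\ph_s'}(\xi)\le C\mu_{\ph_s'}(E)/r$.

On words of length $3r+1$ we have $0\le\xi\le3$. So \eqref{eq.gibbs} and \eqref{eq.sandwich} give $\mu_{\ph'_s}(E)\le C\mu_{\ph_s}(E)$. On $E$, the value of $\bar\psi\circ\pi$ on the subword $w$ differs from $|w|\,m_{\ph_s}(\bar\psi\circ\pi)$ by at least $(c\Lambda/2-2A)\sqrt r$. The maximal inequality \eqref{eq.max} holds uniformly for $s\in I$ by compactness, and it gives $\mu_{\ph_s}(E)\le C/\Lambda^2$. We conclude that $\Psi(s)\le C\ep/(\Lambda^2r)$.

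Fix $\Lambda$ large. Together with \eqref{eq.peak}, this bound gives $|\nabla^3_t\Psi(s_0)|\geq\ep|s_0|/(4r)$ for all large $r$. But $\psi$ and $\psi'$ both lie in $\mathcal F_{I,K}$, so $|\nabla^3_t\Psi(s_0)|\le2\ell K\Lambda^2\omega(\Lambda/\sqrt r)/r$. Letting $r\to\infty$ gives a contradiction.
\end{proof}

\subsection{Correlation}
We use the notation of Theorem \ref{thm.corr}. Let $\mu$ be the Gibbs measure of $\ph=\alpha-s\chi^\ast-\theta(s)\chi$, and let $\zeta=\chi^\ast-\eta\chi$. By \eqref{eq.derivatives} and Theorem \ref{thm.C2}, $\zeta$ has mean zero and positive variance. For an integer $T\geq1$, let $n_T$ be the first $n$ with $\chi_n\geq T$, and put $X_T=\zeta_{n_T}$. We set $n_0=X_0=0$.

Since $\chi$ is a quasimorphism that grows linearly, any $n$ with $\chi_n=T+O(1)$ satisfies $n=n_T+O(1)$. So $X$ has bounded increments, and there is $C_0$ with
\begin{equation}\label{eq.levy}
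|X_{T+T'}-X_T-X_{T'}\circ\sigma^{n_T}|\le C_0\quad\text{for all }T,T'\geq0.
\end{equation}
By \eqref{eq.qb}, the law of $(\sigma^{n_T}x)^+$ given $x_{[0,n_T)}$ is within a factor $e^\Delta$ of $\mu^+$. We refer to this fact together with \eqref{eq.levy} as \emph{quasi-independence}.

From \eqref{eq.max} and $n_T\le CT$ we get $\E\max_{j\le T}|X_j|\le C\sqrt T$. Also $n_T/T\to1/m_\ph(\chi)$ in probability, so \eqref{eq.max} shows that $X_T-\zeta_{\lfloor T/m_\ph(\chi)\rfloor}=o(\sqrt T)$ in probability. Hence $X_T/\sqrt T$ converges in law to a centered Gaussian of some variance $V>0$.

\begin{lemma}\label{lem.upper}
For every $R$ there is $C_R$ such that $\mu(|X_T-z|\le R)\le C_R/\sqrt T$ for all $T\geq1$ and $z\in\R$.
\end{lemma}

\begin{proof}
We may assume that $T$ is large. Let $X'$ be an independent copy of $X$, and let $Y=X-X'$. This process is also quasi-independent, with error $C_1=2C_0$. Consider the non-increasing sequence
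\[
p_T=\Prob(Y_j\geq-C_1\text{ for all }j\le T).
\]
As $Y$ has bounded increments, there are at least $Y_T/C$ times $j\le T$ such that $Y_i\geq Y_j$ for all $j\le i\le T$. A given $j$ has this property with probability at most $Cp_{T-j}$. So the central limit theorem gives
\begin{equation}\label{eq.persist}
\sum_{j\le T}p_j\geq c\sqrt T.
\end{equation}

Choose $j_0$ with $\Prob(Y_{j_0}>3C_1+2)>0$. Call $j\le T$ an \emph{escape time} if $Y_i>Y_j+2$ for all $j+j_0\le i\le j+j_0+T$. By quasi-independence, this has probability at least $cp_T$ given the process up to time $j$. Any interval of length $2$ contains $Y_j$ for at most $j_0$ escape times $j$. Taking expectations, we obtain
\[
cp_TT\le j_0\,\E\Bigl[1+\max_{j\le T}|Y_j|\Bigr]\le C\sqrt T\quad\text{and}\quad cp_T\sum_{j\le T}\Prob(|Y_j|\le1)\le j_0.
\]
The first inequality gives $p_T\le C/\sqrt T$. Applying \eqref{eq.persist} at time $KT$, we get $KTp_T\geq c\sqrt{KT}-C\sqrt T$. For a large fixed $K$ this shows that $p_T\geq c/\sqrt T$.

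By the second inequality, there is $j\in[T/4,T/2]$ with
\[
\sum_{z\in\Z}\mu(\lfloor X_j\rfloor=z)^2\le\Prob(|Y_j|\le1)\le C/\sqrt T.
\]
Splitting $T=j+j+(T-2j)$ and using quasi-independence, we have
\[
\mu(|X_T-z|\le R)\le C\sup_{z'}\Prob(|X_j+X_j'-z'|\le R+2C_0).
\]
The lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem.lower}
There are $R_0,c>0$ such that $\mu(|X_T|\le R_0)\geq c/\sqrt T$ for all large $T$.
\end{lemma}

\begin{proof}
Let $f_T$ be the density of $(X_T+U)/\sqrt T$, where $U$ is independent and uniform in $[0,1]$. These densities are tight, and they are uniformly bounded by Lemma \ref{lem.upper}. In particular their Fourier transforms $\hat f_T$ are bounded in $L^2$.

Fix an interval carrying half of the mass of every $f_T$. For $|u|\geq1$ and any phase $b$, the set of $y$ in this interval with $\cos(uy-b)>\cos\beta$ has length $O(\beta)$. So it has mass at most $1/4$ if $\beta>0$ is small. Hence there is $\gamma>0$ with $|\hat f_T(u)|\le1-\gamma$ for all $|u|\geq1$ and all $T$. By Fourier inversion and the central limit theorem, for $k\geq2$ we have
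\[
\liminf_{T\to\infty}\ \inf_{|y|\le1/\sqrt T}2\pi f_T^{\ast k}(y)\geq\int_{-1}^1e^{-kVu^2/2}\,du-C(1-\gamma)^{k-2}.
\]
Fix $k$ so that the right side is positive. Then a sum of $k$ independent copies of $X_T$ lies in $[-k-1,k+1]$ with probability at least $c/\sqrt T$. Quasi-independence and the bound on the increments give the result for all times between $kT$ and $k(T+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.corr}]
For an integer $T$ let $A(T,R)$ be the set of $g\in\G$ with $\bigl||g|_d-T\bigr|\le R$ and $\bigl||g|_{d_\ast}-\eta|g|_d\bigr|\le R$. Put $\Omega(T,R)=\sum_{\pi(w)\in A(T,R)}\mu(w)$. The constants below may depend on $R$, but not on $T$.

By \eqref{eq.gibbs}, each term of this sum is comparable to $e^{\alpha(w)}e^{-\calI T}$. So Proposition \ref{prop.coding}(2) gives
\[
C^{-1}\Omega(T,R)\le e^{-\calI T}\#A(T,R)\le C\,\Omega(T,R+C).
\]
Suppose that $x^+$ begins with a word $w$ such that $\pi(w)\in A(T,R)$. Then $|w|=n_T+O(1)$ and $X_T=O(1)$. So $\Omega(T,R)\le C/\sqrt T$ by Lemma \ref{lem.upper}. Conversely, if $R$ is large and $|X_T|\le R_0$, then $\pi(x_{[0,n_T)})\in A(T,R)$. So $\Omega(T,R)\geq c/\sqrt T$ by Lemma \ref{lem.lower}.

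Thus, for every large $R$, the number $\#A(T,R)$ is comparable to $e^{\calI T}/\sqrt T$ for all large $T$. As it is a positive integer, we must have $\calI>0$. The set in the theorem contains $A(\lfloor T-R\rfloor,R)$, and it is covered by the sets $A(T',R)$ with $0\le T'\le T$. Summing over $T'$ finishes the proof.
\end{proof}

\end{document}
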